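\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cN}{\mathcal N}
\newcommand{\bp}{\mathbf p}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\SO}{\operatorname{SO}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Shrinking targets and hyperbolic lattice points]{Shrinking target equidistribution of horospheres and the hyperbolic lattice point problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

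\begin{abstract}
Take any hyperbolic orbifold of finite volume and dimension $n\geq4$, and a ball of radius $r\to0$ about any given point. We show that a piece of a horosphere, expanded by a factor $X$, equidistributes on this ball provided that $r\geq X^{-(n-1)/(n+1)-\delta}$, where $\delta>0$ depends only on $n$. We also show that the error term in the hyperbolic lattice point problem is $O(X^{n-2+2/(n+1)-\delta})$ for every lattice and every pair of points. This is a power saving over the bound of Lax--Phillips and Levitan. No arithmetic or genericity assumption is made.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d:=n-1$, let $\HH:=\{(x,h):x\in\RR^d,\ h>0\}$ be the upper half-space model of hyperbolic $n$-space with base point $o:=(0,1)$, let $G$ be its group of orientation-preserving isometries, and let $\Gamma\subset G$ be a lattice, cocompact or not. We normalize Haar measure on $G$ so that it projects to hyperbolic volume, and put $V_\Gamma:=\vol(\Gamma\backslash\HH)$. For a box $I\subset\RR^d$, the piece of horosphere $I\times\{1/X\}$ equidistributes as $X\to\infty$:
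\begin{equation}\label{eq:equi}
\frac1{|I|}\int_I\phi(x,1/X)\,dx\to\frac1{V_\Gamma}\int_{\Gamma\backslash\HH}\phi\qquad(\phi\in C_c(\Gamma\backslash\HH)).
\end{equation}
Since $\Gamma$ may be conjugated, this covers every horosphere, closed or not.

One speaks of \emph{shrinking target equidistribution} when the two sides of \eqref{eq:equi} remain asymptotic while the support of $\phi$ shrinks. Tseng proved this for targets shrinking into a cusp of a surface~\cite{Ts1} or of the space of lattices~\cite{Ts2}, and asked about the critical rate in the cusps of other spaces. In~\cite{Ts1}, a cusp target is renormalized to a fixed target. Here we consider small balls, for which this is not possible:
\[
\phi_{w,r}(m):=\#\{\gamma\in\Gamma:\dist(m,\gamma w)\leq r\}.
\]
For these targets one must count the points of $\Gamma w$ in a shell of thickness $r$. This is also the difficulty in the hyperbolic lattice point problem, which concerns
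\[
\cN(X;z,w):=\#\{\gamma\in\Gamma:\dist(z,\gamma w)\leq\log X\}.
\]
Let $u_j$ be an orthonormal basis of the Laplace eigenfunctions in $L^2(\Gamma\backslash\HH)$ with eigenvalues $s_j(d-s_j)$, $d/2<s_j\leq d$, and put
\[
\mathcal M(X;z,w):=\pi^{d/2}\sum_j\frac{\Gamma(s_j-d/2)}{\Gamma(s_j+1)}u_j(z)\overline{u_j(w)}X^{s_j}.
\]
The classical estimate is
\begin{equation}\label{eq:LP}
\cN(X;z,w)=\mathcal M(X;z,w)+O\big(X^{n-2+\frac2{n+1}}\big).
\end{equation}
It is due to Selberg for $n=2$ (see also Good~\cite{Go}, whose count of double cosets with the same exponent $2/3$ is quoted in~\cite{Ts1}). In general it is due to Lax and Phillips~\cite{LP}, up to a logarithm removed by Levitan~\cite{Le}. It corresponds to targets of radius $X^{-(n-1)/(n+1)}$.

To our knowledge, the exponent in \eqref{eq:LP} has not been improved for general lattices and prescribed points in any dimension. Phillips and Rudnick~\cite{PR} obtained mean value results and lower bounds. Much better upper bounds are available for almost all points; see Chatzakos and Dimakis~\cite{CD} and Voskou~\cite{Vo}. For the modular group and Heegner points of different discriminants, Chatzakos, Cherubini, Lester and Risager~\cite{CCLR} saved a power of $\log X$. In this paper we save a power of $X$, for all lattices and all points, in every dimension $n\geq4$.

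\subsection{Statement of results}

\begin{theo}\label{thm:STE}
For each $n\geq4$ there is $\delta=\delta(n)>0$ such that, for every lattice $\Gamma$, every $w\in\HH$ and every box $I\subset\RR^d$,
\[
\frac1{\vol B(w,r)}\cdot\frac1{|I|}\int_I\phi_{w,r}(x,1/X)\,dx\to\frac1{V_\Gamma}
\]
as $r\to0$, uniformly in all $X$ with $r\geq X^{-\frac{n-1}{n+1}-\delta}$.
\end{theo}

\begin{theo}\label{thm:count}
For each $n\geq4$ there is $\delta=\delta(n)>0$ such that, for every lattice $\Gamma$ and all $z,w\in\HH$,
\[
\cN(X;z,w)=\mathcal M(X;z,w)+O\big(X^{n-2+\frac2{n+1}-\delta}\big)\qquad(X\geq2).
\]
The implied constant depends on $\Gamma$, $z$ and $w$.
\end{theo}

\begin{rema}
The constant $\delta$ is effective and independent of the spectral gap, but it is small, and we do not optimize it. It cannot exceed $2/(n+1)$. Indeed, take the integral points of $\SO^0(1,n)$, with $z=w=o$ and with $\infty$ represented by the null vector $(1,1,0,\dots,0)$. The points of $\Gamma o$ then have heights $1/m$, $m\in\ZZ$, so the horosphere misses the target if $X\in\ZZ+\frac12$ and $r<1/(4X)$. Also $\cosh\dist(o,\gamma o)\in\ZZ$, so $\cN$ has jumps of size $\gg X^{n-2}$ (compare~\cite{PR}). Our method does not reach $n=2$ or $n=3$.
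\end{rema}

\subsection{Outline of the main proofs}
Both theorems follow from cancellation in oscillating sums over a shell of thickness $1/T$, where $T$ is near $X^{d/(d+2)}$ (Proposition~\ref{prop:shell}). We cut the shell into pieces containing about $k=T^\varepsilon$ orbit points each. The sum over a piece is a value of a function $F$ on $\Gamma\backslash G$ with $\|F\|_2^2\ll k$. After thickening, the places at which $F$ is evaluated fill a set of measure about $1/k$. Chebyshev's inequality just fails to exclude that $|F|$ has its trivial size $k$ on all of this set. This is the obstacle in \eqref{eq:LP}.

We remove it with a truncated fourth moment (Section~\ref{sec:moment}). Horospheres depend on $n$ parameters, so for $n\geq4$ their distances from four points in general position can be varied independently. The main work is to show that a random horosphere seldom passes close to four orbit points in special position (Theorem~\ref{thm:degenerate}, proved in Section~\ref{sec:degenerate}). Quadruples lying near an affine plane of the hyperboloid model are rare by the decoupling theorem of Bourgain and Demeter~\cite{BD}. Any other special quadruple persists, in a thicker shell, as the horosphere moves. If there were many of them, thick shells would contain more special quadruples than a variance estimate allows.

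The persistence argument is modelled on the use of polynomial growth by Dani and Margulis~\cite{DM} and Kleinbock and Margulis~\cite{KM98}. The variance estimate splits an incidence count into high and low frequencies, as in Guth, Solomon and Wang~\cite{GSW}. A discrete analogue of the gain from curvature is Zahl's bound for unit distances in $\RR^3$~\cite{Za}, whose proof is quite different.

\section{Functions, coordinates and close returns}

From now on $d\geq3$. Implied constants may depend on $\Gamma,z,w$ and on the test functions. Exponents never do. We write $|\cdot|$ for Lebesgue measure and $e(t):=e^{2\pi it}$.

\subsection{Shell sums and auxiliary functions}
Let $\omega\in C_c^\infty(\RR^d)$ and $\psi\in C^\infty(\RR)$ be real, with $\psi$ supported in $[-1,1]$. Call $\psi$ \emph{balanced} if $\int\psi=0$. Writing $\gamma w=(x_\gamma,h_\gamma)$, define
\begin{align*}
S_1(\omega,\psi;X,T)&:=\sum_{\gamma\in\Gamma}\omega(x_\gamma)\psi\big(T\log(Xh_\gamma)\big),\\
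S_2(\psi;X,T)&:=\sum_{\gamma\in\Gamma}\psi\big(T(\log X-\dist(z,\gamma w))\big).
\end{align*}
For $T\geq1$, each sum has $O(X^d)$ nonzero terms, by comparison of volumes. When $\omega$ is supported in the unit ball and $N\geq1$, our auxiliary function on $\Gamma\backslash G$ is
\begin{equation}\label{eq:F}
F_{\omega,\psi}(g):=\sum_{\gamma\in\Gamma}f(g^{-1}\gamma w),\qquad f(x,h):=\omega(x)\psi\big(T\log(N^{1/d}h)\big).
\end{equation}

\subsection{Local coordinates}
Let $\mathbf n(x)$ be translation by $x$, let $\mathbf a(\lambda)$ be dilation by $\lambda$, and let $\bar{\mathbf n}(y)$ be the conjugate of $\mathbf n(y)$ by inversion in the unit sphere. Let $N$ and $T$ be large. Call $p=(x_p,h_p)\in\HH$ \emph{admissible} if $|x_p|\leq2$ and $\eta_p:=N^{1/d}h_p\in[\frac12,2]$. For $\ell=(y,\rho)\in\RR^d\times\RR$, put
\begin{gather*}
q_p(y):=\eta_p^{-1}\big(1+2x_p\cdot y+(|x_p|^2+h_p^2)|y|^2\big),\\
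s_p(\ell):=\log q_p(y)-\rho,\qquad v_p(\ell):=\nabla\log q_p(y).
\end{gather*}
Then $\nabla s_p=(v_p,-1)$, and a direct computation gives
\[
\mathbf a(e^\rho)\bar{\mathbf n}(y)p=\big(e^\rho v_p/2,\ N^{-1/d}e^{-s_p}\big).
\]
Fix a sufficiently small ball $\cU$ about $0\in\RR^{d+1}$. For $\ell\in\cU$,
\begin{equation}\label{eq:local}
F_{\omega,\psi}\big(g\bar{\mathbf n}(-y)\mathbf a(e^{-\rho})\big)=\sum_p\omega(e^\rho v_p/2)\,\psi(-Ts_p),
\end{equation}
where $p$ runs over the admissible points $g^{-1}\gamma w$, with multiplicity.

On $3\cU$ the derivatives of $s_p$ are bounded, and for each $\ell$ the map $(x_p,\eta_p)\mapsto(v_p,s_p)$ is uniformly bi-Lipschitz. If $\Delta:=|x_p-x_{p'}|\geq N^{-1/d}$, then on $3\cU$
\begin{equation}\label{eq:trans}
|v_p-v_{p'}-2(x_p-x_{p'})|\leq\Delta,\qquad|\nabla(v_p-v_{p'})|\ll\Delta.
\end{equation}
Call a set $\cP$ of admissible points \emph{separated} if the $x_p$ are $N^{-1/d}$-separated. Then $\#\cP\ll N$, and for each $p\in\cP$
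\begin{equation}\label{eq:sep}
\sum_{p':\,0<\Delta\leq\theta}\Delta^{-i}\ll N\theta^{d-i}\qquad(i=1,2).
\end{equation}
By discreteness of $\Gamma$, the points in \eqref{eq:local} form a union of $O(1)$ separated sets, uniformly in $g$.

\begin{lemm}\label{lem:pair}
Let $\Delta=|x_p-x_{p'}|\geq N^{-1/d}$, $A\in C_c^1(3\cU)$ and $\varphi\in L^1(\RR)$. Then
\[
\int A\,\varphi(s_p)\varphi(s_{p'})\,d\ell\ll\|A\|_\infty\|\varphi\|_1^2\,\Delta^{-1}.
\]
If $\varphi$ is supported in $[-\lambda,\lambda]$ and $\int\varphi=0$, the integral is also $\ll\|A\|_{C^1}\|\varphi\|_1^2\,\lambda\Delta^{-2}$.
\end{lemm}

\begin{proof}
Rotate so that $x_p-x_{p'}$ points along the first axis. By \eqref{eq:trans}, $(s_p,s_{p'},y_2,\dots,y_d)$ are coordinates on $3\cU$ with Jacobian $\asymp\Delta$. This gives the first bound. The vector field
\[
\partial/\partial s_{p'}=(v_{p',1}-v_{p,1})^{-1}(\partial_{y_1}+v_{p,1}\partial_\rho)
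\]
and its divergence are $O(1/\Delta)$. Integrate by parts along it, noting that the compactly supported primitive of $\varphi$ has $L^1$-norm at most $2\lambda\|\varphi\|_1$.
\end{proof}

In particular, if $\cP$ is separated, $N\leq T^2$, $\psi$ is balanced, and the $A_p$ are bounded in $C^1_c(2\cU)$, then \eqref{eq:sep} gives
\begin{equation}\label{eq:L2}
\int\Big|\sum_{p\in\cP}A_p\psi(Ts_p)\Big|^2d\ell\ll\#\cP\,(T^{-1}+NT^{-3})\ll\frac{\#\cP}T.
\end{equation}

\subsection{Close returns}
Here we use the hyperboloid model, in which $\langle m,m'\rangle=\cosh\dist(m,m')$ and $o=(1,0,\dots,0)$. Fix a nonzero vector $\zeta$ in the closed forward light cone and put $\beta(m):=\log\langle m,\zeta\rangle$. Both $\log(2\cosh\dist(\cdot,z))$ and $-\log h$ are of this form. Fix $C$. For $R$ large and $e^{-R}\leq\sigma\leq1$, let
\begin{align*}
\Omega&:=\{m\in\HH:\dist(o,m)\leq R+C,\ |\beta(m)-R|\leq\sigma\},\\
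\Omega_\gamma&:=\{m\in\Omega\cap\gamma\Omega:|\nabla\beta(m)-\nabla(\beta\circ\gamma^{-1})(m)|\leq\sigma\}.
\end{align*}

\begin{lemm}\label{lem:return}
There is a finite symmetric set $\Gamma_0\subset\Gamma$, independent of $R$ and $\sigma$, such that $\sum_{\gamma\notin\Gamma_0}\vol\Omega_\gamma\ll\sigma^{d+2}e^{2dR}$.
\end{lemm}

\begin{proof}
Write $m\in\Omega$ as $(\cosh r,\mathbf u\sinh r)$ with $|\mathbf u|=1$. Then $r=R+O(1)$ and $\langle(1,\mathbf u),\zeta\rangle\asymp1$. Also $\nabla\beta(m)$ is within $O(e^{-R})$ of the unit vector pointing away from $o$, since $\langle o,\zeta\rangle\ll1$ while $\langle m,o\rangle\asymp\langle m,\zeta\rangle\asymp e^R$.

Suppose $m\in\Omega_\gamma$, and put $D:=\langle o,\gamma o\rangle$. By excluding finitely many $\gamma$, we may assume that $D$ is large. The points $o$ and $\gamma o$ subtend an angle $O(\sigma)$ at $m$, so $D\ll\sigma^2e^{2R}$. As $\langle\gamma^{-1}m,\gamma^{-1}o\rangle\ll e^R$, the directions of $\gamma^{-1}o$ and of $\gamma^{-1}m\in\Omega$ from $o$ differ by $O(D^{-1/2})$. Hence $\langle o,\gamma\zeta\rangle=\langle\gamma^{-1}o,\zeta\rangle\asymp D$.

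Thus the spatial part of $\gamma\zeta-\zeta$ has length $\asymp D$. Let $\mathbf u_0$ be its direction. From $\langle m,\gamma\zeta\rangle\ll e^R$ we get $|\mathbf u-\mathbf u_0|^2\ll1/D$. From $|\langle m,\gamma\zeta-\zeta\rangle|\ll\sigma e^R$ we get
\[
|\langle(1,\mathbf u),\gamma\zeta-\zeta\rangle|\ll\sigma+De^{-2R}\ll\sigma,
\]
which confines $|\mathbf u-\mathbf u_0|^2$ to an interval of length $O(\sigma/D)$. So $\mathbf u$ lies in a set of measure $O(\sigma D^{-d/2})$. Given $\mathbf u$, the radius $r$ lies in an interval of length $O(\sigma)$. Therefore $\vol\Omega_\gamma\ll\sigma^2e^{dR}D^{-d/2}$. There are $O(D^d)$ elements $\gamma$ in a dyadic range of $D$, and summing over $D\ll\sigma^2e^{2R}$ gives the result.
\end{proof}

\section{An application of the fourth moment method}\label{sec:moment}

The following large deviation estimate is our main tool.

\begin{prop}\label{prop:tail}
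There is $\varepsilon=\varepsilon(d)\in(0,\frac1{10d})$ with the following property. If $k=T^\varepsilon$, $N=kT$ and $\psi$ is balanced, then $F=F_{\omega,\psi}$ satisfies, for large $T$,
\[
\|F\|_{L^2(\Gamma\backslash G)}^2\ll k,\qquad\vol\{g\in\Gamma\backslash G:|F(g)|>k^{7/8}\}\ll k^{-3/2}.
\]
\end{prop}

In this section and in Section~\ref{sec:degenerate}, we have $N=kT$ with $1\leq k\leq N^{1/(10d)}$, and
\[
\sigma_0:=(kN)^{-1/(d+1)}.
\]
Call $\cP$ \emph{well spaced} if it is separated and the points $(x_p,\eta_p)$ are $\sigma_0$-separated. For a tuple $\bp=(p_1,\dots,p_j)$ of distinct points of $\cP$, put
\begin{align*}
H(\bp)&:=\{\ell\in2\cU:|s_{p_i}(\ell)|\leq1/T\text{ for all }i\},\\
J_\bp(\ell)&:=|\nabla s_{p_1}(\ell)\wedge\dots\wedge\nabla s_{p_j}(\ell)|.
\end{align*}
The quantity $J_\bp$ is comparable to the volume of the simplex with vertices $v_{p_1},\dots,v_{p_j}$. Let $\cE_j(\theta)$ be the union, over all such $j$-tuples, of $\{\ell\in H(\bp):J_\bp(\ell)\leq\theta\}$. We postpone the proof of the next result to Section~\ref{sec:degenerate}.

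\begin{theo}\label{thm:degenerate}
Let $j\in\{2,3,4\}$. For every $a>0$ there is $b=b(a,d)>0$ such that, if $k\leq N^b$ and $\cP$ is well spaced, then $|\cE_j(N^{-a})|\ll N^{-b}$.
\end{theo}

\subsection{Proof of Proposition~\ref{prop:tail}}
Where $J_\bp>0$, let $V_1,\dots,V_j$ be the vector fields in the span of the $\nabla s_{p_i}$ with $V_is_{p_{i'}}=\delta_{ii'}$. By Cramer's rule,
\begin{equation}\label{eq:dual}
|V_i|\ll J_\bp^{-1},\qquad|\nabla V_i|\ll J_\bp^{-4}.
\end{equation}
Put $a_0:=1/(5d+5)$.

\begin{lemm}\label{lem:flow}
If $\cP$ is well spaced and $\theta\geq N^{-a_0}$, then, summing over quadruples,
\[
\sum_\bp\big|\{\ell\in H(\bp):N^{-a_0}\leq J_\bp(\ell)\leq\theta\}\big|\ll k^8\theta^{1/3}.
\]
\end{lemm}

\begin{proof}
For $t\in[0,\sigma_0]^4$, apply the time-one map of $\sum t_iV_i$ to the set belonging to $\bp$. This map adds $t_i$ to $s_{p_i}$. By \eqref{eq:dual} and $\sigma_0N^{4a_0}\to0$, it moves points by $o(N^{-a_0})$ and has Jacobian $1+o(1)$. The images for $t\in(3/T)\ZZ^4$ are disjoint. So the sum is
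\[
\ll(T\sigma_0)^{-4}\int_{3\cU}\#\{\bp:|s_{p_i}(\ell)|\leq2\sigma_0\text{ for all }i,\ J_\bp(\ell)\leq2\theta\}\,d\ell.
\]
For fixed $\ell$, each ball of radius $\sigma_0$ contains $v_p$ for only $O(1)$ points with $|s_p|\leq2\sigma_0$. If $J_\bp\leq2\theta$, then for some $i\in\{2,3,4\}$ the point $v_{p_i}$ is within $O(\theta^{1/3})$ of the affine span of its predecessors. This span is a proper subspace, as $d\geq3$. Hence the integrand is $O(\sigma_0^{-4d}\theta^{1/3})$. Finally, $T^{-1}\sigma_0^{-d-1}=k^2$.
\end{proof}

Let $b\leq a_0$ be given by Theorem~\ref{thm:degenerate} for $j=4$ and $a=a_0$. We take $\varepsilon:=b/600$ and $k=T^\varepsilon$.

\begin{lemm}\label{lem:localtail}
Let $\cP$ be well spaced, let $\psi$ be balanced, and let the $A_p$ be real and bounded in $C_c^1(2\cU)$. Put $F_p:=A_p\psi(Ts_p)$. For each fixed $c>0$, the set where $|\sum_pF_p|>ck^{7/8}$ has measure $O(k^{-3/2})$.
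\end{lemm}

\begin{proof}
Let $K:=N^{b/10}$ and $\theta:=K^{-1/2}$, so that $k^9\theta^{1/3}\leq1$. Cover $2\cU$ by a grid of cubes of side $K/N$. Each $H(p)$ meets a proportion $O(K/N)$ of them. So the cubes met by more than $K^2$ of the $H(p)$ have total measure $O(1/K)$. Choose a smooth $W$ with $0\leq W\leq1$ that vanishes on these cubes and satisfies $|\nabla W|\ll N/K$ and $|\{W\neq1\}|\ll1/K$. Since $1/K\leq k^{-2}$, it suffices to prove
\begin{equation}\label{eq:fourth}
\int W\Big(\sum_pF_p\Big)^4d\ell\ll k^2.
\end{equation}

Let $P_i:=\sum_pF_p^i$, and let $Q$ be the sum of $F_{p_1}F_{p_2}F_{p_3}F_{p_4}$ over quadruples of distinct points. Newton's identity reads
\[
Q=P_1^4-6P_1^2P_2+3P_2^2+8P_1P_3-6P_4.
\]
As $|P_3|\leq P_2^{3/2}$ and $P_4\leq P_2^2$, it gives $P_1^4\leq2Q+O(P_2^2)$. By Lemma~\ref{lem:pair} and \eqref{eq:sep}, $\int P_2^2\ll k^2$.

To estimate $\int WQ$, insert $1=\chi(J_\bp/\theta)+(1-\chi(J_\bp/\theta))$ in each term, where $\chi$ is smooth, equals $0$ on $[0,1]$ and equals $1$ on $[2,\infty)$. The primitive $\Psi$ of $\psi$ is supported in $[-1,1]$. In the first part, write $\psi(Ts_{p_1})=T^{-1}V_1\Psi(Ts_{p_1})$ and integrate by parts. The field $V_1$ annihilates the other three factors $\psi(Ts_{p_i})$. The new integrand is therefore supported on $H(\bp)\cap\{J_\bp\geq\theta\}$, and by \eqref{eq:dual} it is
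\[
\ll T^{-1}\big(NK^{-1}\theta^{-1}+\theta^{-4}\big)\ll k\theta.
\]
As $J_\bp$ is bounded, Lemma~\ref{lem:flow} shows that the first part contributes $O(k^9\theta)$. In the second part, the range $N^{-a_0}\leq J_\bp\leq2\theta$ contributes $O(k^8\theta^{1/3})$ by the same lemma. The range $J_\bp\leq N^{-a_0}$ contributes $\ll K^8|\cE_4(N^{-a_0})|\ll1$, by the choice of $W$. Thus $\int WQ\ll1$, and \eqref{eq:fourth} follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tail}]
Haar measure on $\Gamma\backslash G$ is finite and right-invariant. So it suffices to prove the corresponding bounds for \eqref{eq:local}, as a function of $\ell\in\cU$, on average over $g$. The $L^2$ bound follows from \eqref{eq:L2}.

Call an admissible point $p=g^{-1}\gamma w$ \emph{bad} if there is an admissible $p'=g^{-1}\gamma\gamma'w$ with $\gamma'\notin\Gamma_0$ and $|(x_p,\eta_p)-(x_{p'},\eta_{p'})|\leq\sigma_0$. In that case the distances and the directions of $p$ and $p'$ from $o$ agree to within $O(\sigma_0)$. So $\gamma^{-1}go\in\Omega_{\gamma'}$, where $\zeta=2w$, $\sigma\asymp\sigma_0$, and $R$ is one of $O(1/\sigma_0)$ numbers with $e^{dR}\asymp N$. Unfold the sum over $\gamma$ and apply Lemma~\ref{lem:return}. The average number of bad points is
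\[
\ll\sigma_0^{d+1}N^2=N/k=T.
\]
By \eqref{eq:L2}, their contribution to \eqref{eq:local} has mean square $O(1)$. It therefore exceeds $\frac12k^{7/8}$ in absolute value only on a set of measure $O(k^{-7/4})$.

Each remaining point has $O(1)$ neighbors within $\sigma_0$. So the remaining points form $O(1)$ well spaced sets, and we apply Lemma~\ref{lem:localtail} to each.
\end{proof}

\section{Renormalizing a large shell to a small shell}

In this section we prove the following estimate, in which the expected size without cancellation would be $X^d/T$.

\begin{prop}\label{prop:shell}
Let $\kappa:=\varepsilon/8$ and let $\psi$ be balanced. If $T\geq1$ and $X^d\geq T^{d+2-\kappa}$, then
\[
|S_1(\omega,\psi;X,T)|+|S_2(\psi;X,T)|\ll X^dT^{-1-\kappa}.
\]
\end{prop}

Put $Y:=XN^{-1/d}$. Fix $\omega_0$ supported in the unit ball with $\int\omega_0=1$, and fix $g_z\in G$ with $g_zo=z$. Let $\mu_1$ be the image of $\omega(x)\,dx$ under $x\mapsto\mathbf n(x)\mathbf a(1/Y)$. Let $\mu_2$ be the image of the Haar probability measure on the stabilizer $\SO(n)$ of $o$ under $\mathsf k\mapsto g_z\mathsf k\,\mathbf a(1/Y)$.

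\begin{lemm}\label{lem:renorm}
Let $N\geq1$, $T\geq1$, and let $Y\geq T$ be large. For any $\psi$, balanced or not,
\[
S_i=c_iY^d\int F_{\omega_0,\psi}\,d\mu_i+O(X^d/Y)\qquad(i=1,2),
\]
where $c_1=1$ and $c_2=c_2(d)>0$.
\end{lemm}

\begin{proof}
For $i=1$, the term of $\gamma$ on the right is
\[
\psi(T\log(Xh_\gamma))\int\omega(x)Y^d\omega_0(Y(x_\gamma-x))\,dx,
\]
and the integral is $\omega(x_\gamma)+O(1/Y)$.

For $i=2$, the integral of the term of $\gamma$ is the mean of $\omega_0(Yx)\psi(T\log(Xh))$ over the sphere about $o$ of radius $r=\dist(z,\gamma w)$. Only $r=\log X+O(1)$ matters. On this sphere $1+|x|^2+h^2=2h\cosh r$. On its lower part with $|x|\leq1/Y$, we thus have $\log h=-r+O(Y^{-2})$, and normalized area is $c_2^{-1}(1+O(Y^{-2}))\,dx$. So each term is reproduced with error $O(TY^{-2})=O(1/Y)$. In both cases there are $O(X^d)$ terms.
\end{proof}

Let $\cB$ be the set of elements $\mathbf n(x)\mathbf a(e^{t/T})\bar{\mathbf n}(y/T)\mathsf m$ with $|x|,|t|,|y|\leq1$ and $\mathsf m\in\SO(d)$. Its volume is $\asymp T^{-d-1}$. Let $\tilde\mu_i$ be the convolution of $|\mu_i|$, on the right, with normalized Haar measure on $\cB$.

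\begin{lemm}\label{lem:transfer}
If $T$ is large and $Y\geq T$, then for every $\Phi\geq0$ on $\Gamma\backslash G$,
\[
\int\Phi\,d\tilde\mu_i\ll T^{d+1}Y^{-d}\|\Phi\|_1+\|\Phi\|_2.
\]
\end{lemm}

\begin{proof}
Since $|\mu_i|(g\cB^{-1})\ll Y^{-d}$ for every $g$, the density of $\tilde\mu_i$ on $G$ is $O(L)$, where $L:=T^{d+1}Y^{-d}$. Take $\beta=-\log h$ if $i=1$ and $\beta=\log(2\cosh\dist(\cdot,z))$ if $i=2$, and let $R=\log Y$. For $g$ in the support of $\mu_i$, we have $\beta\circ g=R-\log h+O(Y^{-2})$ in $C^1$ on bounded subsets of $\HH$. Hence, for a suitable $\sigma\asymp1/T$, the measure $\tilde\mu_i$ is supported in the set $\mathcal T$ of those $g$ for which $go\in\Omega$ and $g$ takes the downward unit vector at $o$ to within $\sigma/2$ of $\nabla\beta$.

Let $\nu(g):=\#\{\gamma:\gamma g\in\mathcal T\}$ and $\nu':=\max(\nu-\#\Gamma_0,0)$. Unfolding and Lemma~\ref{lem:return} give
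\[
\|\nu'\|_2^2\leq\int_{\Gamma\backslash G}\nu\nu'\leq\sum_{\gamma\notin\Gamma_0}\vol(\mathcal T\cap\gamma\mathcal T)\ll\sigma^d\sum_{\gamma\notin\Gamma_0}\vol\Omega_\gamma\ll L^{-2}.
\]
Now $\int\Phi\,d\tilde\mu_i\ll L\int\Phi\,(1+\nu')$, and we apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:shell}]
We may assume that $T$ is large. Take $k=T^\varepsilon$, $N=kT$ and $F=F_{\omega_0,\psi}$. The hypothesis gives $T^{d+1}Y^{-d}\leq k^{9/8}$, and hence $Y\geq T^{1+\kappa}$.

Consider the basis of the Lie algebra of $G$ given by the vector fields
\[
\partial_{x_i},\qquad x_i\partial_{x_j}-x_j\partial_{x_i},\qquad T^{-1}\mathsf E,\qquad T^{-1}\big((|x|^2+h^2)\partial_{x_i}-2x_i\mathsf E\big)
\]
on $\HH$, where $\mathsf E:=x\cdot\partial_x+h\partial_h$. Its structure constants are bounded independently of $T$. So the Sobolev inequality in the coordinates $(x,t,y,\mathsf m)$ of $\cB$ gives
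\[
\int|F|\,d|\mu_i|\ll\sum_D\int|DF|\,d\tilde\mu_i,
\]
where $D$ runs over the monomials of degree at most $\dim G$ in this basis.

Write $s=T\log(N^{1/d}h)$. Then $T^{-1}h\partial_h=\partial_s$ and $h^2=N^{-2/d}e^{2s/T}$. When $D$ is applied to the function $f$ of \eqref{eq:F}, every term containing a power of $e^{2s/T}$ has a factor $1/T$. Replacing that power by $1$ changes $DF$ by $O(N/T^2)=O(1)$. Up to this error, $DF$ is a linear combination, with bounded coefficients, of finitely many functions $F'=F_{\omega',\psi^{(l)}}$, where $\omega'$ does not depend on $T$. Each derivative $\psi^{(l)}$ is balanced.

Let $\Phi$ equal $|F'|$ where $|F'|>k^{7/8}$, and zero elsewhere. Proposition~\ref{prop:tail} gives $\|\Phi\|_2\ll k^{1/2}$ and $\|\Phi\|_1\ll k^{1/2}k^{-3/4}$. By Lemma~\ref{lem:transfer},
\[
\int|F'|\,d\tilde\mu_i\ll k^{7/8}+k^{9/8}k^{-1/4}+k^{1/2}\ll k^{7/8}.
\]
Lemma~\ref{lem:renorm} now gives $S_i\ll Y^dk^{7/8}+X^d/Y\ll X^dT^{-1-\kappa}$.
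\end{proof}

\section{Equidistribution for thick shells}

The two lemmas of this section are standard.

\begin{lemm}\label{lem:fixed}
As $X\to\infty$, uniformly for $T$ in a bounded subset of $[1,\infty)$,
\[
X^{-d}S_1(\omega,\psi;X,T)\to\frac1{V_\Gamma}\int\omega\cdot\int\psi(Tu)e^{-du}\,du.
\]
\end{lemm}

\begin{proof}
Apply Lemma~\ref{lem:renorm} with $N=1$, so that $Y=X$. For $F\in C_c(\Gamma\backslash G)$, mixing gives $\int F\,d\mu_1\to V_\Gamma^{-1}\int\omega\int F$ as $Y\to\infty$; see~\cite[Section~2]{KM96}. The functions $F_{\omega_0,\psi}$ in question form a precompact family with a common compact support, and their integrals are found by unfolding.
\end{proof}

Fix an even $\varphi\geq0$ in $C_c^\infty(-1,1)$ with $\int\varphi=1$. Put $\Theta(u):=\int_{-\infty}^u\varphi$ and
\[
\cN_T(X):=\sum_{\gamma\in\Gamma}\Theta\big(T(\log X-\dist(z,\gamma w))\big).
\]

\begin{lemm}\label{lem:spectral}
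For large $X$ and $1\leq T\leq X$,
\[
\cN_T(X)=\mathcal M(X;z,w)+O\big((X^dT^{-2}+(XT)^{d/2})\log X\big).
\]
\end{lemm}

\begin{proof}
Let $R=\log X$, and let $\mathsf v_d$ be the volume of the unit ball of $\RR^d$. At the eigenvalue $d^2/4+t^2$, the Selberg transform of the ball of radius $R$ is
\begin{align*}
\mathsf h_R(t)&=\mathsf v_d\int_{-R}^R(2\cosh R-2\cosh u)^{d/2}e^{itu}\,du\\
&=\mathsf v_de^{(d/2+it)R}\int_0^{2R}(1-e^{-u})^{d/2}(1-e^{u-2R})^{d/2}e^{-itu}\,du.
\end{align*}
The transform of the kernel of $\cN_T$ is $\mathsf h(t)=\int\varphi(u)\mathsf h_{R+u/T}(t)\,du$.

For real $t$, separate the two endpoints by a partition of unity. This gives $\mathsf h_R(t)=\sum_\pm e^{(d/2\pm it)R}b_\pm(t,R)$ with $\partial_R^lb_\pm\ll_lR(1+|t|)^{-1-d/2}$. Integrating by parts, we get
\[
\mathsf h(t)\ll_lRX^{d/2}(1+|t|)^{-1-d/2}(1+|t|/T)^{-l}.
\]
For $d/2+it=s_j$, the beta integral and the evenness of $\varphi$ give
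\[
\mathsf h(t)=\pi^{d/2}\frac{\Gamma(s_j-d/2)}{\Gamma(s_j+1)}X^{s_j}+O\big(R(X^dT^{-2}+X^{d/2})\big).
\]
Insert these in the pre-trace formula. By the local Weyl bound, the spectral measure at $z$ or at $w$, including its continuous part, gives mass $O(U^{d+1})$ to $|t|\leq U$ for $U\geq1$. By Cauchy--Schwarz, the real $t$ contribute $O(R(XT)^{d/2})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:STE}}

Let $\Psi$ be smooth and supported in $[-\frac12,\frac12]$, and put $A(T):=TX^{-d}S_1(\omega,\Psi;X,T)$. We first show that
\begin{equation}\label{eq:thin}
A(T)\to\frac1{V_\Gamma}\int\omega\int\Psi\qquad\text{as }T\to\infty\text{ with }X^d\geq T^{d+2-\kappa}.
\end{equation}
The function $\Psi(u)-\frac12\Psi(u/2)$ is balanced. So Proposition~\ref{prop:shell} gives $A(T')-A(T'/2)\ll T'^{-\kappa}$ for $2\leq T'\leq T$. Given $L\geq1$, telescoping yields $A(T)=A(T_0)+O(L^{-\kappa})$ for some $T_0\in[L,2L]$. By Lemma~\ref{lem:fixed}, $A(T_0)$ differs from the claimed limit by $O(1/L)+o(1)$. As $L$ is arbitrary, \eqref{eq:thin} follows. By approximation from above and below, it also holds when $\omega$ is the indicator function of a box and $\Psi(u)=\max(1-16u^2,0)^{d/2}$.

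Now let $T=1/(4r)$ and $u=\log(Xh_\gamma)$. The ball $B(\gamma w,r)$ meets the horosphere $h=1/X$ in the set
\[
|x-x_\gamma|^2\leq2X^{-2}e^u(\cosh r-\cosh u).
\]
This set has diameter $O(r/X)$ and measure $(1+O(r))\mathsf v_d(r/X)^d\Psi(Tu)$. Apply \eqref{eq:thin} to boxes slightly smaller and slightly larger than $I$. We obtain
\[
\int_I\phi_{w,r}(x,1/X)\,dx\sim\frac{|I|}{V_\Gamma}\,\mathsf v_dr^{d+1}\int_{-1}^1(1-u^2)^{d/2}du\sim\frac{|I|}{V_\Gamma}\vol B(w,r)
\]
for $r\geq X^{-d/(d+2-\kappa)}$. This proves the theorem.\qed

\section{Proof of Theorem~\ref{thm:count}}

Put $T_*:=X^{d/(d+2)}$, so that
\[
(XT_*)^{d/2}=X^d/T_*=X^{n-2+\frac2{n+1}}.
\]
Let $\lambda:=\kappa/(2d+4)$ and $T_0:=T_*^{1-\lambda}$, and choose $T_1=2^iT_0\asymp T_*^{1+\lambda}$. Then $T_1^{d+2-\kappa}=o(X^d)$.

The function $\psi(u):=\Theta(2u)-\Theta(u)$ is odd and supported in $[-1,1]$, so it is balanced. Also $\cN_{2T}(X)-\cN_T(X)=S_2(\psi;X,T)$. Sum Proposition~\ref{prop:shell} over $T=T_0,2T_0,\dots,T_1/2$ and use Lemma~\ref{lem:spectral} at $T_0$. For all $X'\asymp X$, this gives
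\begin{align*}
\cN_{T_1}(X')-\mathcal M(X';z,w)&\ll X^dT_0^{-1-\kappa}+\big(X^dT_0^{-2}+(XT_0)^{d/2}\big)\log X\\
&\ll X^dT_*^{-1-\lambda}.
\end{align*}
Finally,
\[
\cN_{T_1}(Xe^{-1/T_1})\leq\cN(X;z,w)\leq\cN_{T_1}(Xe^{1/T_1}),
\]
and $\mathcal M$ varies by $O(X^d/T_1)$ between these two arguments. The theorem follows with $\delta=\lambda d/(d+2)$.\qed

\section{Proof of Theorem~\ref{thm:degenerate}}\label{sec:degenerate}

Throughout this section $\cP$ is well spaced. The group $\Gamma$ plays no further part.

\subsection{Coplanar quadruples}
Put
\[
\xi_p:=(x_p,|x_p|^2,\eta_p)\in\RR^{d+2},\qquad\Lambda:=N^{\frac{11}{7(d+1)}}.
\]
We use decoupling for the cone~\cite[Theorem~1.2]{BD} in the following form. Partition a bounded subset of $\RR^d$ into cubes $\tau$ of side $U^{-1/2}$. Suppose that $f_\tau$ is a function on $\RR^{d+2}$ with Fourier support within $O(1/U)$ of $\{t(x,|x|^2,-1):x\in\tau,\ t\asymp1\}$. Then, for $2\leq r\leq2+4/d$,
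\begin{equation}\label{eq:BD}
\Big\|\sum_\tau f_\tau\Big\|_r\ll_\epsilon U^\epsilon\Big(\sum_\tau\|f_\tau\|_r^2\Big)^{1/2}.
\end{equation}

\begin{lemm}\label{lem:coplanar}
There is $c_0=c_0(d)>0$ with the following property. If $k\leq N^{c_0}$, only $O(N^{3-c_0})$ quadruples in $\cP$ admit real numbers $t_i$ with
\[
N^{-c_0}\leq|t_i|\leq1,\qquad\sum_{i=1}^4t_i=0,\qquad\Big|\sum_{i=1}^4t_i\xi_{p_i}\Big|\leq\frac1\Lambda.
\]
\end{lemm}

\begin{proof}
In this proof, $\lessapprox$ suppresses factors $N^{O(c_0)}$. Choose $\varphi$ with $\widehat\varphi$ smooth, even and nonnegative, equal to $1$ for $\frac12N^{-c_0}\leq|t|\leq3$ and supported in $\frac14N^{-c_0}\leq|t|\leq4$. We may assume that $|\varphi(u)|\lessapprox(1+|u|)^{-2}$, and likewise for the dyadic frequency pieces of $\varphi$. Put
\[
E(\alpha,u):=\sum_p\varphi(\alpha\cdot\xi_p-u)\qquad(\alpha\in\RR^{d+2},\ u\in\RR).
\]
Let $\chi\geq0$ be smooth and supported in the unit ball, with $\widehat\chi\geq0$ and $\widehat\chi\geq1$ on a large fixed ball. Then
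\[
\Lambda^{-d-2}\iint\chi(\alpha/\Lambda)E^4\,du\,d\alpha=\sum_{p_1,\dots,p_4}\int_{\sum t_i=0}\prod_i\widehat\varphi(t_i)\ \widehat\chi\Big(\Lambda\sum_it_i\xi_{p_i}\Big)\,dt.
\]
All terms are nonnegative. A quadruple as in the statement contributes $\gtrapprox\Lambda^{-2}$, from the tube of radius $1/\Lambda$ about the segment joining $t$ to $2t$. So the number to be bounded is
\begin{equation}\label{eq:E4}
\lessapprox\Lambda^{-d}\int_{|\alpha|\leq\Lambda}\int E^4\,du\,d\alpha.
\end{equation}

Split into dyadic ranges $1+|\alpha|\asymp U$. For $\lambda\geq1$, the set of bounded $(x,\eta)$ with $|\alpha\cdot(x,|x|^2,\eta)-u|\leq\lambda$ has volume $O(\lambda/U)$. Indeed, if the coefficient of $|x|^2$ is $\gg U$, then $x$ lies in a spherical shell of that volume for each $\eta$; otherwise the gradient is $\gg U$, or $U\ll1$. The spacing of $\cP$ thus gives
\begin{equation}\label{eq:sup}
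|E(\alpha,u)|\lessapprox N(\sigma_0+1/U).
\end{equation}
A ball of radius $1/U$ contains $\lessapprox1+NU^{-d-1}$ of the $\xi_p$. So Plancherel in $u$ and the large sieve in $\alpha$ give
\[
\int_{|\alpha|\ll U}\int E^2\,du\,d\alpha\lessapprox U^{d+2}N(1+NU^{-d-1}).
\]
Together with \eqref{eq:sup}, this shows that the ranges $U\leq N^{1/d}$ contribute to \eqref{eq:E4}
\[
\lessapprox\Lambda^{-d}N^{4+\frac2d-\frac2{d+1}}\leq N^{3-\frac1{21(d+1)}}.
\]

Now let $N^{1/d}\leq U\ll\Lambda$. Write $\alpha=(\alpha',c)$, where $c$ is the coefficient of $\eta$, and fix $c$. Let $E_\tau$ be the part of $E$ with $x_p\in\tau$. Multiply it by a Schwartz function of $\alpha'$ that is $\geq1$ for $|\alpha'|\ll U$ and has Fourier support in a ball of radius $N^{-c_0}/U$, and call the product $f_\tau$. As the $x_p$ are $1/U$-separated,
\[
\sum_\tau\|f_\tau\|_2^2\lessapprox NU^{d+1}.
\]
Note that $\sigma_0\ll U^{-1/2}$ and $\sigma_0U\geq1$. Over each $\sigma_0$-cube of $x$, the condition $|\alpha\cdot\xi_p-u|\leq1$ confines $\eta_p$ to an interval of length $O(\sigma_0(U+|\alpha'|)/|c|)$. Hence
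\[
\|f_\tau\|_\infty\lessapprox NU^{-d/2}\min(1,\sigma_0U/|c|).
\]
Take $r=2+3/d$. Apply \eqref{eq:BD} to each dyadic frequency piece of $\varphi$, and then H\"older's inequality to the $O(U^{d/2})$ cubes $\tau$. We get
\begin{align*}
\int_{|\alpha'|\ll U}\int|E|^r\,du\,d\alpha'&\lessapprox U^{3/4}\big(NU^{-d/2}\min(1,\sigma_0U/|c|)\big)^{3/d}NU^{d+1}\\
&=U^{d+1/4}N^{1+3/d}\min(1,\sigma_0U/|c|)^{3/d}.
\end{align*}
As $3/d\leq1$, the integral of the last factor over $|c|\ll U$ is $\lessapprox U\sigma_0^{3/d}$. Bound the remaining factor $|E|^{4-r}$ by \eqref{eq:sup}. This range then contributes to \eqref{eq:E4}
\[
\lessapprox\Lambda^{-d}U^{d+5/4}N^3\sigma_0^2\ll\Lambda^{5/4}N^{3-\frac2{d+1}}=N^{3-\frac1{28(d+1)}}.
\]
Taking $c_0$ small finishes the proof.
\end{proof}

\subsection{Crowded subspaces}
Let $k\leq M\leq N^{1/(3d+3)}$ and $\sigma:=M/N$. Cover $2\cU$ by a grid of cubes $B$ of side $\sigma$, with centers $\ell_B$. Put
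\[
Z(B):=\{p\in\cP:|s_p(\ell_B)|\leq C_1\sigma\},
\]
where $C_1$ is a large constant.

\begin{lemm}\label{lem:variance}
Let $\Pi\subset\RR^d$ be an affine subspace of codimension $m\geq1$, and let $\theta\leq1$ satisfy $M\theta^m\geq1$. Let $n_\Pi(B)$ be the number of $p\in Z(B)$ with $v_p(\ell_B)$ within $2\theta$ of $\Pi$. Then, for a suitable constant $C_2$,
\[
\sum_{B:\ n_\Pi(B)>C_2kM\theta^m}|B|\,n_\Pi(B)^2\ll M\theta^m.
\]
\end{lemm}

\begin{proof}
Note that $\theta\geq1/M\geq\sigma_0\geq\sigma$. Let $\chi$ be a cutoff equal to $1$ within $3\theta$ of $\Pi$ and to $0$ beyond $4\theta$. Let $\varphi\geq0$ be a fixed bump function equal to $1$ on a sufficiently long interval about $0$. For $\ell\in B$,
\[
n_\Pi(B)\leq\frac\sigma{\sigma_0}\sum_p\chi(v_p)\varphi\Big(\frac{s_p}{\sigma_0}\Big)+\sum_p\chi(v_p)\Big(\varphi\Big(\frac{s_p}\sigma\Big)-\frac\sigma{\sigma_0}\varphi\Big(\frac{s_p}{\sigma_0}\Big)\Big).
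\]
By the spacing of $\cP$, the first term is $\ll\sigma\sigma_0^{-d-1}\theta^m=kM\theta^m$. So on the cubes in question the second term is at least $\frac12n_\Pi(B)$. Integrate its square against a fixed cutoff in $3\cU$. The diagonal terms give $O(\sigma N\theta^m)=O(M\theta^m)$. By Lemma~\ref{lem:pair} and \eqref{eq:sep}, the others give $\ll N^2\sigma^2\sigma_0/\theta\leq M^3\sigma_0\leq1$.
\end{proof}

\subsection{The induction}

\begin{proof}[Proof of Theorem~\ref{thm:degenerate}]
For $j=2$ we have $J_\bp\asymp\Delta$. So Lemma~\ref{lem:pair} and \eqref{eq:sep} give $|\cE_2(\theta)|\ll k^2\theta^{d-1}$, which suffices.

Let $j\in\{2,3\}$, and assume the theorem for tuples of length at most $j$. We prove it for $j+1$, and may assume that $a$ is small. Put $m:=d+1-j\geq1$ and $\theta:=N^{-a/2}$, and define $M$ by
\[
\theta^m=M^{-0.55}.
\]
Then $N^{a/2}\leq M\leq N^{1/(3d+3)}$. Let $a'>0$ be sufficiently small in terms of $a$ and $d$, and assume that $k\leq N^{a'}$. From now on, $\lessapprox$ suppresses factors $N^{O(a')}$, the constant in the exponent depending only on $d$.

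By induction, $\cE':=\cE_2(N^{-a'})\cup\cE_j(N^{-a'})$ has measure $O(N^{-b'})$ if $k\leq N^{b'}$, for some $b'>0$. Let $\ell\in\cE_{j+1}(N^{-a})\setminus\cE'$. Then there are a $j$-tuple $\bp$ and a further point $p$ such that
\begin{equation}\label{eq:witness}
\begin{gathered}
\ell\in H(\bp,p),\qquad J_\bp(\ell)>N^{-a'},\qquad\dist(v_p(\ell),\Pi_\bp(\ell))\leq\theta/8,\\
x_{p_1},\dots,x_{p_j},x_p\text{ are at mutual distances}\gg N^{-a'}.
\end{gathered}
\end{equation}
Here $\Pi_\bp(\ell)$ is the affine span of the $v_{p_i}(\ell)$, which has codimension $m$. We bound the measure of these $\ell$ in three steps.

\smallskip
\emph{Step 1: crowded tuples.} Put $M_0:=C_2kM^{0.45}$. Call $\bp\in Z(B)^j$ \emph{crowded in $B$} if some affine subspace of codimension $m$ through the points $v_{p_i}(\ell_B)$ lies within $\theta$ of $v_{p'}(\ell_B)$ for more than $M_0$ points $p'\in Z(B)$.

The affine subspaces of codimension $m$ form a manifold of dimension $jm$. So those meeting a bounded set have a $\theta'$-net of size $O(\theta'^{-jm})$. First take $\theta'^m=M^{-0.2}$ and apply Lemma~\ref{lem:variance} to each member of this net. Outside a set of cubes of measure $\ll M^{0.2j}M^{-0.8}\leq M^{-0.2}$, the $2\theta$-neighborhood of every such subspace contains $v_{p'}(\ell_B)$ for at most $C_2kM^{0.8}$ points $p'\in Z(B)$. Discard the exceptional cubes.

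Next apply Lemma~\ref{lem:variance} to each member $\Pi$ of a $\theta$-net. Summing over the remaining cubes, we get
\begin{align*}
\sum_B|B|\,\#\{\bp\text{ crowded in }B\}&\leq\sum_\Pi\ \sum_{B:\ n_\Pi(B)>M_0}|B|\,n_\Pi(B)^j\\
&\lessapprox M^{0.55j}M^{0.8(j-2)}M^{0.45}\leq M^{j-0.1}.
\end{align*}
On $B$, each $s_{p_i}$ is affine up to $O(\sigma^2)=O(1/T)$. So the part of $H(\bp)\cap B$ on which $J_\bp>N^{-a'}$ has measure $\lessapprox M^{-j}|B|$. Therefore the points $\ell$ that satisfy \eqref{eq:witness} with $\bp$ crowded in the cube of $\ell$ have measure $\lessapprox M^{-0.1}$.

\smallskip
\emph{Step 2: coplanar tuples.} Fix $\bp$. Let $\cS$ be the set of $\ell$ that satisfy \eqref{eq:witness} for some $p$ and in whose cube $\bp$ is not crowded. Let
\[
\Sigma:=\{s_{p_1}=\dots=s_{p_j}=0\}.
\]
Flowing along the fields in \eqref{eq:dual} shows that every point of $\cS$ is within $r_0/2$ of $\Sigma$, for some $r_0\lessapprox1/N$. Let $\cS^*$ be the set of points of $\Sigma$ within $r_0$ of $\cS$. By Fubini's theorem,
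\begin{equation}\label{eq:fubini}
|\cS|\ll r_0^j\,\mathrm{area}(\cS^*)\lessapprox N^{-j}\,\mathrm{area}(\cS^*),
\end{equation}
where area is $m$-dimensional.

We identify $\Sigma$ with its projection $\{y:q_{p_1}(y)=\dots=q_{p_j}(y)\}$. The $q_p$ have scalar Hessians. So, if $\cS$ is not empty, $\Sigma$ is part of an affine subspace, or of a round sphere of radius $\gtrapprox1$, of dimension $m$. Cover $\cS^*$ by $\lessapprox1$ stereographic charts
\[
y=y_0+\frac{u+\varkappa|u|^2\mathbf e}{1+\varkappa^2|u|^2},\qquad u\in Q_0.
\]
Here $y_0\in\cS^*$, the vector $\mathbf e$ is the inward unit normal, $2\varkappa$ is the curvature, and $Q_0$ is a cube of side $N^{-O(a')}$ centered at $0$ in the tangent space. We take $Q_0$ so small that $\varkappa|u|\leq1$ and $J_\bp\gg N^{-a'}$ on it. For every $p\in\cP$, the function
\[
f_p(u):=(1+\varkappa^2|u|^2)\big(q_p(y)-q_{p_1}(y)\big)
\]
is a polynomial of degree at most two, and $|f_p|\asymp|s_p|$ on the chart.

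Call $\bp$ \emph{coplanar} if, in some chart, $\sup_{Q_0}|f_p|\leq N^{-1/2}$ for some $p$ satisfying the second line of \eqref{eq:witness}. Suppose this happens, and write $p_{j+1}=p$. The gradients of the $q_{p_i}-q_{p_1}$, $2\leq i\leq j$, span the normal space of $\Sigma$ at $y_0$. So we may subtract from $q_p-q_{p_1}$ a combination of these polynomials, with coefficients $\lessapprox1$, to obtain
\[
A_2|y-y_0|^2+A_1\cdot(y-y_0)+A_0
\]
with $A_1$ tangent to $\Sigma$. This polynomial is $O(N^{-1/2})$ on the chart. Evaluating at $u=0$ and at two opposite points in the direction of $A_1$, we get $|A_0|,|A_1|,|A_2|\lessapprox N^{-1/2}$.

Thus there are $\lambda_i$ with $|\lambda_i|\lessapprox1$, $\lambda_{j+1}=1$ and $\sum\lambda_i=0$ such that $\sum\lambda_iq_{p_i}$ has coefficients $\lessapprox N^{-1/2}$. For $t_i:=\lambda_i/\eta_{p_i}$, this gives
\[
\Big|\sum_{i=1}^{j+1}t_i(1,\xi_{p_i})\Big|\lessapprox N^{-1/2}+N^{-2/d}.
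\]
The right side is smaller than $1/\Lambda$ by a fixed power of $N$. Any three of the vectors $(1,x_{p_i},|x_{p_i}|^2)$ have wedge product $\gtrapprox1$. Indeed, the numbers $|x_{p_i}-x_{p_{i'}}|^2$ are their products for a fixed bilinear form, and the corresponding $3\times3$ determinant is twice the product of the three squared distances. It follows that $j=3$ and that all $|t_i|\gtrapprox1$. After adjusting $t_4$ so that $\sum t_i=0$ and rescaling, Lemma~\ref{lem:coplanar} applies. So there are no coplanar pairs, and $O(N^{3-c_0})$ coplanar triples. By \eqref{eq:fubini}, their sets $\cS$ have total measure $\lessapprox N^{-c_0}$.

\smallskip
\emph{Step 3: persistence.} Let $\bp$ not be coplanar. We work in one chart, rescale $Q_0$ to the unit cube, and continue to write $\cS^*$ for the part of $\cS^*$ in it. For each $u\in\cS^*$ there is a point $p$ with
\[
|f_p(u)|\lessapprox1/N,\qquad\dist(v_p,\Pi_\bp)\leq\theta/4\text{ at }u,\qquad\sup_{Q_0}|f_p|>N^{-1/2}.
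\]
Let $Q$ be the largest dyadic cube containing $u$ on which $|s_p|\leq\sigma$, and let $\mathcal F$ be the set of pairs $(p,Q)$ obtained in this way. For each $p$, the cubes $Q$ are disjoint.

Since $f_p$ is quadratic, $\sup_{Q_0}|f_p|\ll\mathrm{side}(Q)^{-2}\sup_Q|f_p|$. So $Q$ has side $\ll(\sigma N^{1/2})^{1/2}\leq N^{-1/5}$, and hence $\dist(v_p,\Pi_\bp)\leq\theta/2$ throughout $Q$. Suppose that $Q$ contains a point of $\cS^*$, and let $B$ be the cube of a point of $\cS$ within $r_0$ of it. Then $p\in Z(B)$, and $v_p(\ell_B)$ is within $\theta$ of $\Pi_\bp(\ell_B)$. As $\bp$ is not crowded in $B$, each point of $\cS^*$ lies in $Q$ for at most $M_0$ pairs $(p,Q)\in\mathcal F$. Therefore
\begin{equation}\label{eq:overlap}
\sum_{(p,Q)\in\mathcal F}|Q\cap\cS^*|\leq M_0.
\end{equation}

The Remez inequality~\cite{BG} states that, for a nonzero polynomial $f$ of degree at most two on a cube $Q'$,
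\[
|\{u\in Q':|f(u)|\leq\lambda\sup\nolimits_{Q'}|f|\}|\ll\lambda^{1/2}|Q'|.
\]
On the parent of $Q$ we have $\sup|f_p|\gg\sigma=M/N$. So the points $u$ giving rise to a given pair $(p,Q)$ have measure $\lessapprox M^{-1/2}|Q|$.

The cubes with $|Q\cap\cS^*|\leq M^{-1/40}|Q|$ together cover a part of $\cS^*$ of measure at most $M^{-1/40}$, as one sees by passing to the maximal ones. By \eqref{eq:overlap}, the other pairs satisfy $\sum|Q|\leq M^{1/40}M_0$. Hence
\[
|\cS^*|\lessapprox M^{-1/40}+M^{-1/2}M^{1/40}M^{0.45}\ll M^{-1/40}.
\]
Sum over the charts and over the $O(N^j)$ tuples $\bp$, using \eqref{eq:fubini}. Together with Steps 1 and 2, this gives
\[
|\cE_{j+1}(N^{-a})|\ll N^{-b'}+N^{O(a')}\big(M^{-1/40}+N^{-c_0}\big).
\]
Since $M\geq N^{a/2}$, choosing first $a'$ and then $b$ sufficiently small completes the induction.
\end{proof}

\end{document}
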